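\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=red,linkcolor=blue,linktocpage]{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{coro}[lm]{Corollary}
\newtheorem{teo}[lm]{Theorem}
\theoremstyle{definition}
\newtheorem{oss}[lm]{Remark}
\newtheorem{defi}[lm]{Definition}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title[Uniqueness on convex sets]{Uniqueness of positive solutions\\ for some superlinear equations on convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet problem for $-\Delta u=f(u)$ on an arbitrary bounded convex set, in any dimension. We assume that $f$ is convex and that $f(t)/t$ is a strictly increasing concave function of $\log t$. We prove that there is at most one positive solution. More generally, every non-negative solution is a sum of disjoint translates of a single log-concave function. This covers the Euler-Lagrange equations of the Nash inequality, of the Gagliardo-Nirenberg inequalities with $1<q<2$ and of the logarithmic Sobolev inequality.
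\par
The proof involves no linearization. We lift each solution to a solution of a system in two more dimensions, and we compare two such liftings through a coupling of diffusions.
\end{abstract}

\maketitle
\begin{center}
\begin{minipage}{10cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Setting of the problem}
Let $N\ge 2$ and let $\Omega\subset\R^N$ be an open bounded set. We are concerned with the problem
\begin{equation}
\label{eq}
-\Delta u=f(u)\ \mbox{ in }\Omega,\qquad u\ge 0\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ on }\partial\Omega,
\end{equation}
in the {\it superlinear} case, i.e., when $f(t)/t$ is strictly increasing. The model nonlinearities are
\begin{equation}
\label{model}
f(t)=\mu\,t+\frac{t^{q-1}-t}{q-2},\qquad \mu\in\R,\quad 1\le q<2^*,
\end{equation}
where $2^*$ is the Sobolev exponent and the fraction means $t\,\log t$ for $q=2$. After multiplying $u$ by a constant, \eqref{model} gives the three equations
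\[
-\Delta u=\lambda\,u+u^{q-1}\quad (q>2),\qquad -\Delta u=u\,\log u\quad (q=2),\qquad -\Delta u=\lambda\,u-u^{q-1}\quad (q<2).
\]
All of them are superlinear. They are solved by the extremals of the sharp inequalities which link $\|\nabla u\|_{L^2}$, $\|u\|_{L^2}$ and $\|u\|_{L^q}$ on $\Omega$: respectively, the Poincar\'e-Sobolev inequality, the logarithmic Sobolev inequality and the Gagliardo-Nirenberg inequality (Nash's one, for $q=1$).
\par
If $f(t)/t$ is strictly decreasing, a positive solution of \eqref{eq} is unique whatever the shape of $\Omega$, see \cite{BO}. In the superlinear case the shape matters, and uniqueness may fail in annuli and dumbbells. The central question, which goes back to \cite{GNN} and to Dancer \cite{Da} for the Lane-Emden equation $-\Delta u=u^{q-1}$, is whether {\it convexity} of $\Omega$ is enough to restore it.

\subsection{Previous results}
We begin with $q>2$. On planar convex sets, Lin \cite{Lin} proved that the Lane-Emden equation has only one positive solution of minimal energy, see also \cite{BF}. The uniqueness of all positive solutions was known on doubly symmetric planar sets \cite{Da,DGP}. It has now been obtained by Chen, Luo, Peng, Zhong and Zhou \cite{CLPZZ} on smooth planar convex sets, and by Bartolucci, Cosentino, Dutta and Thizy \cite{BCDT} on all planar convex sets. Both proofs rest on a Cauchy-Riemann system and are two-dimensional in nature.
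\par
For $N\ge 3$, the question is open. One can argue by perturbation, when $q$ is close to the homogeneous exponent, with a threshold depending on $\Omega$. This is the method of \cite[Lemma 3]{Lin}, which Brasco and Lindgren \cite{BL} extended to the extremals of the Poincar\'e-Sobolev constants of the $p-$Laplacian. Their paper singles out the passage from extremals to all positive solutions as a hard problem, and it was the starting point of the present one.
\vskip.2cm\noindent
For $q=2$, a log-concave solution on convex sets was constructed by Gallo, Mosconi and Squassina \cite{GMS}. Jeon and Seo \cite{JS} have shown that this is the only positive solution, in every dimension (see \cite[Remark 1.5]{JS} for an independent proof on smooth sets). This is the closest result to ours. Their proof applies Bochner's formula to $\log(u_1/u_2)$. It depends on a feature peculiar to the logarithm, namely that $f(u_1)/u_1-f(u_2)/u_2$ is a function of $u_1/u_2$.
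\vskip.2cm\noindent
For $1\le q<2$, the strong minimum principle fails and solutions may have a free boundary. In $\R^N$, the ground state is radial and compactly supported, see \cite{CL} for $q=1$ and \cite{CEF,Gui} for $1<q<2$. For bounded sets we refer to \cite{DH}, where the one-dimensional case is described. We know of no uniqueness result which is valid on all convex sets of dimension $N\ge 3$, either for these equations or for any superlinear equation other than the logarithmic one.

\subsection{Main results}
Throughout the paper, $f:[0,+\infty)\to\R$ is of class $C^2$ on $(0,+\infty)$ and $f(0)=0$. Continuity at the origin is not required. We set
\[
h(t)=t\,f'(t)-f(t),\qquad \mbox{ for } t>0,
\]
and we assume that
\begin{equation}
\label{H}
h>0,\qquad h \mbox{ is non-decreasing},\qquad t\mapsto\frac{h(t)}{t} \mbox{ is non-increasing}.
\end{equation}
The first condition gives superlinearity. The second one says that $f$ is convex and the third one that $f(t)/t$ is concave in the variable $\log t$. For the family \eqref{model} we have $h(t)=t^{q-1}$, so that \eqref{H} holds exactly for $1\le q\le 2$. Any positive concave $h\in C^1((0,+\infty))$ is admissible, as well.

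\begin{defi}
A {\it solution} of \eqref{eq} is a non-negative weak solution $u\in W^{1,2}_0(\Omega)\cap L^\infty(\Omega)$, extended by $0$ outside $\Omega$. Such a function is continuous. We call it a {\it bump} if the open set $\{u>0\}$ is non-empty and connected.
\end{defi}

\begin{teo}
\label{teo:main}
Let $\Omega\subset\R^N$ be an open bounded convex set and let $f$ satisfy \eqref{H}. Then:
\begin{enumerate}
\item[(i)] any two bumps are translates of each other;
\vskip.1cm
\item[(ii)] if $u$ is a bump and $M=\max u$, the set $\{u>0\}$ is convex and on this set
\[
-D^2\log u\ge \frac{h(M)}{4\,M}\,\mathrm{Id};
\]
\item[(iii)] every non-trivial solution is a finite sum of bumps, with disjoint positivity sets.
\end{enumerate}
In particular, problem \eqref{eq} has at most one solution which is positive in $\Omega$. When it exists, there are no other non-trivial solutions.
\end{teo}

No regularity or symmetry is asked of $\Omega$, and no bound on the energy or on the Morse index is asked of the solutions. Translations can not be removed from the statement, since $\Omega$ may contain the support of an entire solution. On strictly convex sets this is the only obstruction.

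\begin{coro}
\label{coro:strict}
Under the assumptions of Theorem \ref{teo:main}, suppose that $\partial\Omega$ contains no segments. Then either \eqref{eq} has at most one non-trivial solution, or every bump is radially symmetric about some point and solves the equation in the whole $\R^N$.
\end{coro}

For the model case, let $\lambda_1(\Omega)$ be the first Dirichlet eigenvalue and let $1\le q<2$. For $\lambda>\lambda_1(\Omega)$, we denote by $\Gamma>0$ the sharp constant in the Gagliardo-Nirenberg inequality
\begin{equation}
\label{GN}
\lambda\,\int_\Omega |\varphi|^2\,dx\le \int_\Omega |\nabla \varphi|^2\,dx+\Gamma\,\left(\int_\Omega |\varphi|^q\,dx\right)^\frac{2}{q},\qquad \mbox{ for } \varphi\in W^{1,2}_0(\Omega).
\end{equation}
When $q=1$, the symbol $u^{q-1}$ stands for the characteristic function of $\{u>0\}$.

\begin{coro}
\label{coro:GN}
Let $1\le q<2$ and let $\Omega\subset\R^N$ be an open bounded convex set. Problem \eqref{eq} for the equation
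\[
-\Delta u=\lambda\,u-u^{q-1},
\]
has a non-trivial solution if and only if $\lambda>\lambda_1(\Omega)$. In this case there is exactly one bump up to translations, and the extremals of \eqref{GN} are precisely the non-zero multiples of the bumps.
\end{coro}

\begin{oss}
Convexity can not be dropped: for $q=2$, uniqueness fails on suitable annuli by \cite[Theorem 1.4]{JS}. On the other hand, we stress that Theorem \ref{teo:main} does {\it not} cover the range $q>2$ of \eqref{model}, where the third condition in \eqref{H} is violated. Thus Dancer's question for the Lane-Emden equation in dimension $N\ge 3$ is not settled here.
\end{oss}

\subsection{Some comments on the proof}
The main enemy is a solution made of several distant peaks, in a long and almost cylindrical set. A sum of such peaks solves the equation up to an arbitrarily small error. An argument which excludes it must therefore lose nothing when it compares two translates of the same function. For the logarithmic equation such an argument is available, thanks to the behaviour of the equation under multiplication by constants. In general, we produce the missing structure by adding variables.
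\par
Given a bump $u$, we join it to $0$ by a non-increasing solution of
\[
\Delta_x U+2\,\tau\,U_{\tau\tau}+f(U)=0\ \mbox{ in }\Omega\times(0,+\infty),\qquad U(\cdot,0)=u.
\]
If $\tau=|y|^2/2$, the Laplacian in $y\in\R^k$ acts on radial functions as $2\,\tau\,\partial^2_\tau+k\,\partial_\tau$. So this is the original equation on $\Omega\times\R^k$, with $k=0$. We then set $\sigma=-U_\tau$ and read $U$ and $\sigma$ as functions of $X=(x,y)\in\Omega\times\R^2$. They solve
\begin{equation}
\label{system}
-\Delta U=f(U)+2\,\sigma,\qquad -\Delta \sigma=f'(U)\,\sigma.
\end{equation}
Although $u$ is unstable, the linearized operator at $U$ has the positive solution $\sigma$. Moreover, the components of $X+\nabla U/\sigma$ are harmonic with respect to the weight $\sigma^2$.
\par
Given two bumps, we drive the diffusions with invariant densities $\sigma_1^2$ and $\sigma_2^2$ by the same Brownian motion. We exhibit an explicit function $\Phi$ of the two positions which is a supermartingale. Assumption \eqref{H} gives the sign of its drift, while the convexity of $\Omega$ controls it at the boundary. In a stationary regime the drift must vanish, and this forces $\sigma_2$ to be a multiple of a translate of $\sigma_1$.
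\par
Several ingredients have antecedents. System \eqref{system} is the stationarity condition for the bosonic part of the Lagrangian of Parisi and Sourlas \cite{PS}, whose dimensional reduction relates the dimensions $N+2$ and $N$. The equation for $U$ is a semilinear endpoint case of the extension problem of \cite{CS}. Two-point functions are a classical tool for log-concavity \cite{Ko,AC}, and so are diffusions with a common noise \cite{Bo}. The use of a stationary coupling to prove uniqueness is modelled on \cite{FS}.

\subsection{Plan of the paper}
Section \ref{sec:2} collects some basic facts. In Section \ref{sec:3} we construct the lifting, and in Section \ref{sec:4} we study the function $\Phi$. The main results are proved in Section \ref{sec:5}. Two appendices contain an elementary inequality and a gradient estimate on convex sets.

\section{Preliminaries}
\label{sec:2}

\subsection{Notation}
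From now on, $\Omega$ is an open bounded convex set and \eqref{H} is in force. We write $d(x)=\mathrm{dist}(x,\partial\Omega)$ and denote by $w\in W^{1,2}_0(\Omega)$ the solution of $-\Delta w=1$. Comparison with slabs gives $0<w\le C\,d$, thus $w$ is Lipschitz by the interior gradient estimate.
\par
Points of $\R^{N+2}$ are written $X=(x,y)$, with $x\in\R^N$ and $y\in\R^2$. We write $\nabla_x$ and $\Delta_x$ for the operators in the variable $x$ only. The symbol $W^{2,r}_{\rm loc}$ always means ``for every finite $r$''. We use freely the interior estimates and the maximum principle for such functions, see \cite[Chapter 9]{GT}, and the fact that their second derivatives vanish almost everywhere on their zero set.

\subsection{Basic properties}
We have $(f(t)/t)'=h(t)/t^2$ and $f''(t)=h'(t)/t$. Moreover $h(1)\,t\le h(t)\le h(1)$ for $0<t\le 1$, so that
\[
t\,f(1)-h(1)\,(1-t)\le f(t)\le t\,f(1)+h(1)\,t\,\log t,\qquad \mbox{ for } 0<t\le 1.
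\]
Thus $f$ is bounded on bounded sets and there is $t_0>0$ such that
\begin{equation}
\label{small}
f(t)\le -t,\qquad \mbox{ for } 0\le t\le t_0.
\end{equation}
Every solution $u$ then satisfies $0\le u\le C\,w$, belongs to $W^{2,r}_{\rm loc}(\Omega)$ and is Lipschitz on $\R^N$.

\begin{lm}
\label{lm:components}
Let $u$ be a solution and let $\omega$ be a connected component of $\{u>0\}$. Then $u\,1_\omega$ is a bump.
\end{lm}
\begin{proof}
The function $u\,1_\omega$ is Lipschitz and vanishes outside $\Omega$. We set $\theta_\delta=\min\{1,u/\delta\}$. For $\varphi\in C^\infty_0(\Omega)$, the test function $\varphi\,\theta_\delta$ gives
\[
\frac{1}{\delta}\,\int_{\{0<u<\delta\}}|\nabla u|^2\,\varphi\,dx=\int_\Omega \big(f(u)\,\varphi-\langle\nabla u,\nabla \varphi\rangle\big)\,\theta_\delta\,dx.
\]
Both $f(u)$ and $\nabla u$ vanish on $\{u=0\}\cap\Omega$. By the equation, the right-hand side then tends to $0$ with $\delta$. Hence $\delta^{-1}\,|\nabla u|^2\,1_{\{0<u<\delta\}}$ tends to $0$ in $L^1_{\rm loc}(\Omega)$. It is now enough to test with $\varphi\,\theta_\delta\,1_\omega$ and let $\delta\to 0$.
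\end{proof}

The next fact is the counterpart of \cite[Lemma 2.2]{BL}.

\begin{lm}
\label{lm:order}
Let $u$ be a bump and let $v\le u$ be a solution. Then $v\equiv 0$ or $v\equiv u$.
\end{lm}
\begin{proof}
By testing each equation with the other solution, we find
\[
\int_{\{v>0\}} u\,v\,\left(\frac{f(u)}{u}-\frac{f(v)}{v}\right)dx=0.
\]
Since $f(t)/t$ is strictly increasing, we get $v=u$ on $\{v>0\}$. This set is then open and relatively closed in the connected set $\{u>0\}$.
\end{proof}

\subsection{Diffusions}
We need the following standard facts, for which we refer to \cite[Chapters 3 \& 4]{Kh} and \cite[Chapters 4 \& 6]{Pi}.

\begin{prop}
\label{prop:diff}
Let $D\subset\R^n$ be open and connected and let $\sigma\in C^2(D)\cap L^2(D)$ be positive. We set $b=\nabla \log\sigma$ and $L=\Delta+2\,\langle b,\nabla\rangle$. Suppose that there is a positive function $\Psi\in C^2(D)$, whose sublevel sets are compact subsets of $D$, such that $L\Psi\le K\,\Psi$ for a constant $K$. Then, if $B_t$ is a Brownian motion, the equation
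\[
dX_t=2\,b(X_t)\,dt+\sqrt{2}\,dB_t,
\]
has a unique strong solution for every starting point in $D$. This solution stays in $D$ for all times and depends continuously (in probability) on the starting point. The probability measure proportional to $\sigma^2\,dX$ is invariant and ergodic.
\end{prop}

Indeed, $e^{-K\,t}\,\Psi(X_t)$ is a positive local supermartingale, which prevents $X_t$ from leaving $D$. Invariance then follows from the symmetry of $L$ in $L^2(\sigma^2\,dX)$, and ergodicity from the positivity of the transition density.

\section{A lifted problem}
\label{sec:3}

In this section $u$ is a fixed bump. We set
\[
\omega=\{u>0\},\qquad M=\max u,\qquad \Lambda=\max\{f'(M),1\},\qquad \kappa=\frac{h(M)}{2\,M}.
\]
We have $f'\le \Lambda$ on $(0,M]$. Together with \eqref{small}, this shows that
\[
g(t):=\Lambda\,t-f(t)\quad \mbox{ is non-decreasing on } [0,M].
\]

\subsection{Construction}
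We use the operator $\mathcal{A}=\Delta_x+2\,\tau\,\partial^2_\tau$.

\begin{prop}
\label{prop:ext}
There exists $U\in C(\overline\Omega\times[0,+\infty))\cap W^{2,r}_{\rm loc}(\Omega\times(0,+\infty))$, non-increasing in $\tau$, such that
\[
\mathcal{A}U+f(U)=0\ \mbox{ a.\,e.},\qquad U(\cdot,0)=u,\qquad 0\le U(x,\tau)\le \frac{C}{\tau^2}.
\]
\end{prop}
\begin{proof}
{\it Step 1: a barrier.} For $\delta>0$ and $\varphi=(u-\delta)_+$, the equation gives
\[
\int_\omega \big(|\nabla \varphi|^2-f'(u)\,\varphi^2\big)\,dx=\int_\omega\big(\delta\,f'(u)-h(u)\big)\,\varphi\,dx\le \int_\omega \big(\delta\,\Lambda-h(u)\big)\,\varphi\,dx.
\]
This is negative for $\delta$ small. Thus on some smooth connected open set $\omega'\Subset\omega$ the operator $-\Delta-f'(u)$ has first Dirichlet eigenvalue $-2\,\nu<0$. Let $\phi>0$ be a corresponding eigenfunction. By scaling, the first Dirichlet eigenvalue of $-2\,\tau\,\partial_\tau^2$ on $(T,2\,T)$ is proportional to $1/T$. We choose $T$ so that it equals $\nu$ and call $j>0$ an eigenfunction. On $Q=\omega'\times(T,2\,T)$ we set
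\[
z=s\,\phi(x)\,j(\tau),\qquad \overline U=u-z.
\]
For $s>0$ small enough we have $\overline U>0$ and, by Taylor's formula,
\begin{equation}
\label{barrier}
\mathcal{A}\overline U+f(\overline U)=f(u-z)-f(u)+f'(u)\,z-\nu\,z\le 0,\qquad \mbox{ in } Q.
\end{equation}
Observe that $\overline U=u$ on $\partial Q$, while $\overline U<u$ in $Q$.
\vskip.2cm\noindent
{\it Step 2: iteration.} We extend $g$ by constants outside $[0,M]$ and call $G$ a primitive, which is convex and Lipschitz. For $\varepsilon>0$ small, let $\mathcal{C}=\Omega\times(\varepsilon,1/\varepsilon)\supset Q$. We set $V_0=0$ and define $V_{k+1}$ as the minimizer in $W^{1,2}(\mathcal{C})$ of the convex functional
\[
V\mapsto\iint_{\mathcal{C}}\left[|V_\tau|^2+\frac{1}{\tau}\,\left(\frac{|\nabla_x V|^2}{2}+G(V)-\Lambda\,V_k\,V\right)\right]dx\,d\tau,
\]
with datum $u$ on $\{\tau=\varepsilon\}$ and $0$ on the rest of $\partial\mathcal{C}$. Then $V_{k+1}\in C(\overline{\mathcal{C}})\cap W^{2,r}_{\rm loc}(\mathcal{C})$ and
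\[
\mathcal{A}V_{k+1}=\beta_{k+1}-\Lambda\,V_k,\qquad \mbox{ with } \beta_{k+1}\in\partial G(V_{k+1}) \mbox{ a.\,e.}
\]
The comparison principle holds for this equation, because $\partial G$ is monotone. Since $\mathcal{A}u=g(u)-\Lambda\,u$, we get by induction $V_k\le V_{k+1}\le u$. In the same way, \eqref{barrier} gives $V_k\le \overline U$ in $Q$.
\par
We claim that each $V_k$ is non-increasing in $\tau$. Assume this for $V_k$ and consider
\[
P(x,\tau,\tau')=V_{k+1}(x,\tau')-V_{k+1}(x,\tau),\qquad x\in\Omega,\ \varepsilon<\tau<\tau'<1/\varepsilon.
\]
We have $P\le 0$ on the boundary of this set, since $0\le V_{k+1}\le u$. Almost everywhere on $\{P>0\}$ it holds
\[
\Delta_x P+2\,\tau\,P_{\tau\tau}+2\,\tau'\,P_{\tau'\tau'}=\mathcal{A}V_{k+1}(x,\tau')-\mathcal{A}V_{k+1}(x,\tau)\ge 0.
\]
The maximum principle yields $P\le 0$, as claimed.
\par
Finally, $|\mathcal{A}(u-V_k)|$ is bounded independently of $k$ and $\varepsilon$, while $\mathcal{A}\sqrt{\tau}\le -1/2$ for $\tau\le 1$. By comparison on $\Omega\times(\varepsilon,1)$, we get $u-V_k\le C\,\sqrt{\tau}$ for $k\ge 1$, with $C$ independent of $k$ and $\varepsilon$.
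\vskip.2cm\noindent
{\it Step 3: passage to the limit.} We let $k\to\infty$ and then $\varepsilon\to 0$ along a sequence. By interior estimates, we obtain a limit $U\in W^{2,r}_{\rm loc}$, non-increasing in $\tau$, with
\begin{equation}
\label{sqrt}
0\le U\le u,\qquad u-U\le C\,\sqrt{\tau},\qquad U\le \overline U \mbox{ in } Q.
\end{equation}
In particular $U$ is continuous up to the boundary. The equation holds on $\{U>0\}$ by locally uniform convergence. It holds almost everywhere on $\{U=0\}$, since both terms vanish there.
\vskip.2cm\noindent
{\it Step 4: decay.} Let $v(x)=\lim_{\tau\to\infty}U(x,\tau)$. In the variable $\varrho=\sqrt{2\,\tau}$ we have $\mathcal{A}=\Delta_x+\partial_\varrho^2-\varrho^{-1}\,\partial_\varrho$. We translate in $\varrho$ and argue as in Step 3. This shows that $v\in W^{2,r}_{\rm loc}(\Omega)$ and $-\Delta v=f(v)$. Since $0\le v\le u$, the function $v$ vanishes continuously on $\partial\Omega$, thus it is a solution of \eqref{eq}. By \eqref{sqrt} it differs from $u$. Lemma \ref{lm:order} gives $v\equiv 0$, and the convergence is uniform by Dini's Theorem.
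\par
Take $\tau_0\ge 12$ such that $U\le t_0$ for $\tau\ge\tau_0$. In this range $\mathcal{A}U\ge U$ by \eqref{small}, while $\mathcal{A}\tau^{-2}=12\,\tau^{-3}\le \tau^{-2}$. We conclude that $U\le t_0\,(\tau_0/\tau)^2$ for $\tau\ge \tau_0$.
\end{proof}

\subsection{The system in dimension $N+2$}
We set $\sigma=-U_\tau\ge 0$. This function is continuous on $\Omega\times(0,+\infty)$ and there it vanishes wherever $U$ does. We regard $U$ and $\sigma$ as functions on $\R^{N+2}$, by putting $\tau=|y|^2/2$ and extending them by $0$ for $x\notin\Omega$. On functions which are radial in $y$ we have $dy=2\,\pi\,d\tau$ and
\begin{equation}
\label{laplace}
\Delta=\mathcal{A}+2\,\partial_\tau.
\end{equation}
Proposition \ref{prop:ext} and an integration by parts in $\tau$ give
\begin{equation}
\label{mass}
\int_{\R^2}\sigma(x,y)\,dy=2\,\pi\,u(x),\qquad U\in L^1(\R^{N+2}),\qquad (1+|y|^2)\,\sigma\in L^1(\R^{N+2}).
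\end{equation}

\begin{lm}
\label{lm:bounded}
The function $\sigma$ is bounded and continuous on $\{y\not=0\}$, and it tends to $0$ as $|X|\to\infty$.
\end{lm}
\begin{proof}
We first show that
\begin{equation}
\label{sub}
\Delta\sigma+\Lambda\,\sigma\ge 0,\qquad \mbox{ in }\mathcal{D}'(\R^{N+2}).
\end{equation}
By averaging over the rotations of $y$, it is enough to consider test functions $0\le \varphi(x,\tau)\in C^\infty_0(\R^N\times[0,+\infty))$. We set $Z=u-U$, so that $\sigma=Z_\tau$ and
\[
\mathcal{A}Z+\Lambda\,Z=g(u)-g(U)=:R.
\]
The function $R$ is bounded, non-negative and non-decreasing in $\tau$. Let $\eta$ be smooth, concave and non-decreasing, with $\eta(0)=0$ and $\eta=1$ on $[1,+\infty)$. For $\delta>0$ we set $\chi=\eta(w/\delta)$ and $\psi=\chi\,\varphi_\tau$. Then $\Delta_x\chi$ is bounded and non-positive in $\Omega$. We have
\begin{equation}
\label{veryweak}
\iint Z\,\big(\Delta_x\psi+2\,(\tau\,\psi)_{\tau\tau}+\Lambda\,\psi\big)\,dx\,d\tau=\iint R\,\psi\,dx\,d\tau,
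\end{equation}
where the integrals are over $\Omega\times(0,+\infty)$. To see this, we test the equation for $Z$ with $\psi\,\zeta(w/\varepsilon)\,\zeta(\tau/\varepsilon')$, where $\zeta$ is smooth, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,+\infty)$. Since $Z$ and $|\psi|$ are at most $C\,w$, the terms containing derivatives of the first cut-off are bounded and supported in $\{w\le 2\,\varepsilon\}$. They disappear as $\varepsilon\to 0$. By \eqref{sqrt}, those containing derivatives of the second cut-off are $O(1/\sqrt{\varepsilon'})$ and supported in $\{\tau\le 2\,\varepsilon'\}$. They disappear as $\varepsilon'\to 0$.
\par
We integrate by parts in $\tau$, by using $Z(\cdot,0)=0$. Then \eqref{veryweak} becomes
\[
\iint \sigma\,\big(\Delta_x(\chi\,\varphi)+2\,\chi\,(\tau\,\varphi_\tau)_\tau+\Lambda\,\chi\,\varphi\big)\,dx\,d\tau=-\iint R\,\chi\,\varphi_\tau\,dx\,d\tau\ge 0,
\]
where the sign comes from the properties of $R$. We now observe that
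\[
\Delta_x(\chi\,\varphi)\le \chi\,\Delta_x\varphi+2\,\langle\nabla_x\chi,\nabla_x\varphi\rangle,
\]
and
\[
\iint\sigma\,|\nabla_x\chi|\,dx\,d\tau\le \frac{C}{\delta}\,\int_{\{0<w<\delta\}}u\,dx\le C\,|\{0<w<\delta\}|.
\]
By letting $\delta\to 0$ and recalling \eqref{laplace}, we get \eqref{sub}.
\vskip.2cm\noindent
By \eqref{sub}, the function $e^{\sqrt{\Lambda}\,t}\,\sigma(X)$ is subharmonic in $(X,t)\in\R^{N+3}$. The mean value inequality gives
\[
\sigma(X)\le C\,\int_{B_1(X)}\sigma\,dX'.
\]
Thus $\sigma$ is bounded and vanishes at infinity. It remains to prove that it vanishes continuously on $\partial\Omega\times\R^2$. Let $S(r)$ be the essential supremum of $\sigma$ on $\{x\in\Omega,\, d(x)\le r\}$. If a ball of radius $2\,r$ is centered in this set, by convexity a fixed fraction $c_N>0$ of its volume lies in $\{x\notin\Omega\}$. The mean value inequality gives
\[
S(r)\le (1-c_N)\,e^{2\,\sqrt{\Lambda}\,r}\,S(3\,r).
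\]
Hence $S(r)\to 0$ as $r\to 0$.
\end{proof}

We set $\mathcal{O}=\{U>0\}\subset\Omega\times\R^2$. This open set is connected, since $\omega$ is connected and $U$ is non-increasing in $|y|$.

\begin{prop}
\label{prop:system}
We have $U\in C^3(\mathcal{O})$, $\sigma\in C^2(\mathcal{O})$ and the system \eqref{system} holds in $\mathcal{O}$. The function $U$ is Lipschitz on $\R^{N+2}$ and $\Delta U$ is bounded in $\Omega\times\R^2$. Moreover,
\begin{equation}
\label{lower}
\sigma\ge \kappa\,U,\qquad \mbox{ in }\mathcal{O}.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{laplace}, the first equation holds almost everywhere in $\Omega\times(\R^2\setminus\{0\})$. The second one is obtained in $\mathcal{O}\setminus\{y=0\}$ by differentiating $\mathcal{A}U+f(U)=0$ with respect to $\tau$. The set $\{y=0\}$ has codimension $2$, so it is removable for bounded functions with locally bounded Laplacian. Thus the two equations extend to $\Omega\times\R^2$ and $\mathcal{O}$ respectively, and Schauder theory gives the regularity in $\mathcal{O}$. The Lipschitz bound follows from $0\le U\le C\,d$ and the interior gradient estimate.
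\par
By the strong minimum principle, we have $\sigma>0$ in $\mathcal{O}$. Picone's inequality then gives
\begin{equation}
\label{picone}
\int_{\mathcal{O}}\big(|\nabla\varphi|^2-f'(U)\,\varphi^2\big)\,dX\ge 0,
\end{equation}
for every Lipschitz $\varphi$ with compact support in $\mathcal{O}$. We set $z=\kappa\,U-\sigma$. By \eqref{H} we have $h(U)\ge 2\,\kappa\,U$, so that
\[
\Delta z+f'(U)\,z=\kappa\,\big(h(U)-2\,\sigma\big)\ge 2\,\kappa\,z.
\]
For $\delta>0$, the function $\varphi=(z-\delta)_+$ is supported in the compact set $\{\kappa\,U\ge \delta\}$. We test the last inequality with $\varphi$ and use \eqref{picone}. This yields
\[
2\,\kappa\,\int_{\mathcal{O}} z\,(z-\delta)_+\,dX\le \delta\,\int_{\mathcal{O}} f'(U)\,(z-\delta)_+\,dX\le \delta\,\Lambda\,\kappa\,\int_{\mathcal{O}} U\,dX.
\]
As $\delta\to 0$, we get $z\le 0$.
\end{proof}

\subsection{The associated diffusion}
On $\mathcal{O}$ we define
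\[
b=\nabla\log\sigma,\qquad L=\Delta+2\,\langle b,\nabla\rangle,\qquad \rho=\frac{U}{\sigma},\qquad \xi=\frac{\nabla U}{\sigma},\qquad a=\frac{h(U)}{\sigma}.
\]
The second equation in \eqref{system} implies that for every $C^2$ function $\varphi$
\begin{equation}
\label{transform}
L\left(\frac{\varphi}{\sigma}\right)=\frac{\Delta\varphi+f'(U)\,\varphi}{\sigma}.
\end{equation}
We apply this to $U$ and to its partial derivatives. With $L$ acting componentwise, we obtain
\begin{equation}
\label{table}
L\rho=a-2,\qquad L\xi=-2\,b,\qquad LX=2\,b,\qquad L\log\sigma=|b|^2-f'(U),\qquad \nabla\rho=\xi-\rho\,b.
\end{equation}
Next, we set $D=\mathcal{O}\setminus\{y=0\}$, which is still connected, and
\[
\Psi=\frac{\ell(y)}{\sigma},\qquad \mbox{ where } \ell(y)=1+\log\left(1+\frac{1}{|y|^2}\right).
\]
For $y\not=0$ we have $\Delta\ell=4\,(1+|y|^2)^{-2}\le 4\,\ell$. Thus \eqref{transform} gives
\begin{equation}
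\label{lyap}
L\Psi\le (\Lambda+4)\,\Psi,\qquad \mbox{ in } D.
\end{equation}
By Lemma \ref{lm:bounded}, the sublevel sets of $\Psi$ are compact subsets of $D$. Therefore Proposition \ref{prop:diff} applies. We call $m$ the invariant probability measure, proportional to $\sigma^2\,dX$. Since $\sigma$ is bounded, \eqref{mass} implies
\begin{equation}
\label{integrable}
\Psi+|y|^2\in L^1(m).
\end{equation}

\section{A two-point function}
\label{sec:4}

Let $u_1$ and $u_2$ be two bumps, possibly equal. We attach the index $i\in\{1,2\}$ to the objects built from $u_i$ in Section \ref{sec:3}. For a pair of functions $\varphi_i$ on $D_i$, we use the notation
\[
[\varphi]=\varphi_1(X_1)-\varphi_2(X_2),\qquad (X_1,X_2)\in D_1\times D_2.
\]
In particular $[X]=X_1-X_2$. We consider the Markov process $\mathbf{X}_t=(X_{1,t},X_{2,t})$ defined by
\begin{equation}
\label{coupling}
dX_{i,t}=2\,b_i(X_{i,t})\,dt+\sqrt{2}\,dB_t,\qquad i=1,2,
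\end{equation}
with the {\it same} Brownian motion in both equations. Its generator is
\[
\mathcal{L}=\sum_{k=1}^{N+2}\left(\frac{\partial}{\partial X_1^k}+\frac{\partial}{\partial X_2^k}\right)^2+2\,\langle b_1,\nabla_{X_1}\rangle+2\,\langle b_2,\nabla_{X_2}\rangle,
\]
and we have the product rule
\begin{equation}
\label{product}
\mathcal{L}\big([\varphi]\,[\psi]\big)=[\varphi]\,[L\psi]+[\psi]\,[L\varphi]+2\,\langle[\nabla\varphi],[\nabla\psi]\rangle.
\end{equation}
The key object of the paper is the $C^2$ function
\[
\Phi=-\langle[\xi],[X]\rangle+[\rho]\,[\log\sigma]-\frac{1}{2}\,\big|[X]\big|^2.
\]

\begin{prop}
\label{prop:key}
On $D_1\times D_2$ we have
\[
\mathcal{L}\Phi\le -\mathcal{G},\qquad \mbox{ where }\quad \mathcal{G}=(\rho_1+\rho_2)\,\big|[b]\big|^2.
\]
\end{prop}
\begin{proof}
We use \eqref{product} and \eqref{table}. Since $[\nabla X^k]=0$ for every $k$, we get
\[
\mathcal{L}\big(-\langle[\xi],[X]\rangle\big)=2\,\langle[b],[X]\rangle-2\,\langle[\xi],[b]\rangle,\qquad \mathcal{L}\left(-\frac{1}{2}\,\big|[X]\big|^2\right)=-2\,\langle[b],[X]\rangle,
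\]
and
\[
\mathcal{L}\big([\rho]\,[\log\sigma]\big)=[a]\,[\log\sigma]+[\rho]\,\big[|b|^2\big]-[\rho]\,[f'(U)]+2\,\langle[\xi]-[\rho\,b],[b]\rangle.
\]
In the sum, the terms containing $[X]$ or $[\xi]$ cancel. Moreover,
\[
[\rho]\,\big[|b|^2\big]-2\,\langle[\rho\,b],[b]\rangle=\big\langle(\rho_1-\rho_2)\,(b_1+b_2)-2\,\rho_1\,b_1+2\,\rho_2\,b_2,[b]\big\rangle=-\mathcal{G}.
\]
We arrive at the identity
\[
\mathcal{L}\Phi=-\mathcal{G}+[a]\,[\log\sigma]-[\rho]\,[f'(U)].
\]
By applying Lemma \ref{lm:inequality} twice, we find
\[
\begin{split}
-[\rho]\,[f'(U)]&=\frac{U_1}{\sigma_1}\,\big(f'(U_2)-f'(U_1)\big)+\frac{U_2}{\sigma_2}\,\big(f'(U_1)-f'(U_2)\big)\\
&\le a_1\,\log\frac{h(U_2)}{h(U_1)}+a_2\,\log\frac{h(U_1)}{h(U_2)}=-[a]\,[\log h(U)].
\end{split}
\]
Therefore $\mathcal{L}\Phi\le -\mathcal{G}-[a]\,[\log a]\le -\mathcal{G}$.
\end{proof}

Near the boundary $\Phi$ may be as large as $1/\sigma_i$, so the previous inequality can not be integrated without further information. The next lemma provides it, and it is here that the convexity of $\Omega$ is essential.

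\begin{lm}
\label{lm:below}
There exists $C>0$ such that
\begin{equation}
\label{dominated}
|\Phi|\le C\,\sum_{i=1}^2\big(\Psi_i(X_i)+|y_i|^2\big).
\end{equation}
For every $\varepsilon>0$, there exists $C_\varepsilon>0$ such that
\begin{equation}
\label{below}
\Phi\ge -C_\varepsilon-\varepsilon\,\big(\Psi_1(X_1)+\Psi_2(X_2)\big).
\end{equation}
\end{lm}
\begin{proof}
Since $\nabla_y U_i=-\sigma_i\,y$, we can write
\[
\Phi=-\frac{\langle\nabla_x U_1,x_1-x_2\rangle}{\sigma_1}-\frac{\langle\nabla_x U_2,x_2-x_1\rangle}{\sigma_2}+[\rho]\,[\log\sigma]-\frac{|x_1-x_2|^2}{2}+\frac{|y_1-y_2|^2}{2}.
\]
The functions $\sigma_i$ and $\nabla U_i$ are bounded and $\Psi_i\ge 1/\sigma_i$. By \eqref{lower}, the functions $\rho_i$ are bounded as well. Thus
\[
\big|[\rho]\,[\log\sigma]\big|\le C\,\big(|\log\sigma_1|+|\log\sigma_2|\big)\le C_\varepsilon+\frac{\varepsilon}{2}\,\left(\frac{1}{\sigma_1}+\frac{1}{\sigma_2}\right).
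\]
This already gives \eqref{dominated}. By Proposition \ref{prop:system} and Lemma \ref{lm:gradient}, there is $t>0$ such that
\[
\langle\nabla_x U_1(X_1),x_1-x_2\rangle\le \frac{\varepsilon}{2},\qquad \mbox{ whenever } U_1(X_1)\le t.
\]
If instead $U_1(X_1)>t$, then $\sigma_1\ge\kappa_1\,t$ and the first term of $\Phi$ is bounded. The second term is treated in the same way, and \eqref{below} follows.
\end{proof}

We say that a probability measure on $D_1\times D_2$ is {\it admissible} if its marginals are bounded by $C\,m_1$ and $C\,m_2$, for some constant $C$.

\begin{prop}
\label{prop:stationary}
Let $\pi_0$ be admissible. Then the process \eqref{coupling} has an invariant probability measure $\pi$, with marginals $m_1$ and $m_2$, such that
\[
\int\mathcal{G}\,d\pi=0\qquad \mbox{ and }\qquad \int\Phi\,d\pi\le \int\Phi\,d\pi_0.
\]
\end{prop}
\begin{proof}
We start the process with law $\pi_0$ and call $\pi_t$ its law at time $t$. Since $m_1$ and $m_2$ are invariant, all the measures $\pi_t$ are admissible with the same constant. Hence they form a tight family on $D_1\times D_2$. By \eqref{dominated} and \eqref{integrable}, the function $\Phi$ is uniformly integrable with respect to them.
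\par
Fix $T>0$ and $\varepsilon>0$, and set $K=4+\max\{\Lambda_1,\Lambda_2\}$. By It\^o's formula, Proposition \ref{prop:key} and \eqref{lyap}, the process
\[
\Phi(\mathbf{X}_t)+\int_0^t\mathcal{G}(\mathbf{X}_s)\,ds+\varepsilon\,e^{K\,(T-t)}\,\big(\Psi_1(X_{1,t})+\Psi_2(X_{2,t})\big),\qquad 0\le t\le T,
\]
is a local supermartingale. It is integrable at $t=0$ and it is bounded from below by \eqref{below}. By Fatou's Lemma, its mean at time $T$ does not exceed its mean at time $0$. By letting $\varepsilon\to 0$ and using \eqref{integrable}, we obtain
\begin{equation}
\label{dissipation}
\int\Phi\,d\pi_T+\int_0^T\left(\int\mathcal{G}\,d\pi_t\right)dt\le \int\Phi\,d\pi_0.
\end{equation}
Along a sequence $T\to\infty$, the averages $T^{-1}\int_0^T\pi_t\,dt$ converge weakly to an admissible measure $\pi$. The transition semigroup preserves bounded continuous functions, so $\pi$ is invariant by the Krylov-Bogoliubov argument. Its marginals are invariant and absolutely continuous with respect to the ergodic measures $m_i$, thus they coincide with them.
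\par
The first integral in \eqref{dissipation} is bounded and $\mathcal{G}$ is continuous and non-negative. After dividing by $T$, we get $\int\mathcal{G}\,d\pi=0$. Finally, \eqref{dissipation} gives $\int\Phi\,d\pi_t\le\int\Phi\,d\pi_0$ for every $t$. This passes to the averages and, by uniform integrability, to their limit.
\end{proof}

\section{Proofs of the main results}
\label{sec:5}

\begin{proof}[Proof of Theorem \ref{teo:main}]
We take the three statements in turn.
\vskip.2cm\noindent
{\it Part 1: uniqueness.} Let $u_1,u_2$ be two bumps and let $\pi$ be any measure given by Proposition \ref{prop:stationary}, for example the one obtained from $\pi_0=m_1\otimes m_2$. We run the process \eqref{coupling} with initial law $\pi$. Since $\int\mathcal{G}\,d\pi=0$ and $\rho_i>0$, almost surely we have
\[
b_1(X_{1,t})=b_2(X_{2,t}),\qquad \mbox{ for a.\,e. } t>0.
\]
The two equations in \eqref{coupling} have the same noise. Hence $H=X_{2,t}-X_{1,t}$ does not depend on time.
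\par
Each component is a stationary ergodic process. By Birkhoff's Theorem, almost surely its occupation measure on $[0,T]$ converges weakly to $m_i$ as $T\to\infty$. It follows that $m_2$ is almost surely the translate of $m_1$ by $H$. In particular, $H$ is the difference of the barycenters of $m_2$ and $m_1$. So it is deterministic and, by the symmetry in $y$, it has the form $H=(x_0,0)$. We have proved that for some $c>0$
\[
\sigma_2(x+x_0,y)=c\,\sigma_1(x,y),\qquad \mbox{ for a.\,e. } (x,y)\in\R^{N+2}.
\]
We integrate in $y$ and use \eqref{mass}. This gives $u_2(\cdot+x_0)=c\,u_1$. By comparing the two equations, we get $f(c\,u_1)=c\,f(u_1)$ on $\{u_1>0\}$. Since $f(t)/t$ is strictly increasing, we must have $c=1$.
\vskip.2cm\noindent
{\it Part 2: concavity.} We now take $u_1=u_2=u$, with the same lifting. Then $H=0$ in Part 1. Thus every measure $\pi$ given by Proposition \ref{prop:stationary} is concentrated on the diagonal, where $\Phi=0$. It follows that $\int\Phi\,d\pi_0\ge 0$ for every admissible $\pi_0$. The uniform distribution on a small ball of $D\times D$ is admissible, therefore
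\[
\Phi\ge 0,\qquad \mbox{ on } D\times D.
\]
For a unit vector $e\in\R^{N+2}$, we divide $\Phi(X+s\,e,X)$ by $s^2$ and let $s\to 0$. We get
\[
-\langle\partial_e\xi,e\rangle+\partial_e\rho\,\partial_e\log\sigma\ge \frac{1}{2}.
\]
Since $\xi=\rho\,\nabla\log U$ and $\log\sigma=\log U-\log\rho$, this is the same as
\[
-\rho\,\partial^2_e\log U-\frac{(\partial_e\rho)^2}{\rho}\ge \frac{1}{2}.
\]
By \eqref{lower} we deduce $-\partial_e^2\log U\ge\kappa/2$ in $D$, and then in $\mathcal{O}$ by continuity. On $\{y=0\}$, this is the desired estimate for $u$.
\par
To see that $\omega=\{u>0\}$ is convex, consider the pairs of points of $\omega$ which are joined by a segment contained in $\omega$. They form a non-empty open subset of $\omega\times\omega$. On such a segment $\log u$ is concave, so $u$ is at least the smaller of its values at the endpoints. This shows that the subset is also relatively closed. By connectedness, it is the whole $\omega\times\omega$.
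\vskip.2cm\noindent
{\it Part 3: conclusion.} By Lemma \ref{lm:components}, a non-trivial solution is a sum of bumps with disjoint positivity sets. By Part 1 these sets have the same volume, so there are finitely many of them. Finally, suppose that some solution $u$ is positive in $\Omega$. Any bump has the form $u(\cdot-x_0)$ with $\Omega+x_0\subset\Omega$. Since $\Omega$ is bounded, this forces $x_0=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:strict}]
Suppose that there are two non-trivial solutions. By Theorem \ref{teo:main}, there are two bumps $u$ and $u(\cdot-x_0)$ with $x_0\not=0$. Then $u$ solves the equation in $\Omega$ and in $\Omega-x_0$, and it vanishes outside the intersection of these sets. Thus it solves the equation outside the compact set
\[
E=\partial\Omega\cap(\partial\Omega-x_0).
\]
Let $\Omega'$ be the projection of $\Omega$ on $x_0^\perp$. The length of the chord of $\Omega$ parallel to $x_0$ is a strictly concave function on $\Omega'$, so its level sets are negligible. Every point of $E$ is the lower endpoint of one of these chords, with length $|x_0|$. The lower endpoints form a locally Lipschitz graph over $\Omega'$, hence $\mathcal{H}^{N-1}(E)=0$.
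\par
Consequently, there are cut-off functions which vanish near $E$, tend to $1$ almost everywhere and whose gradients tend to $0$ in $L^1$. Since $u$ is Lipschitz, it solves the equation in $\R^N$. We move the barycenter of $u$ to the origin. Then the compositions of $u$ with orthogonal maps are bumps in a large ball, and they have the same barycenter. By Theorem \ref{teo:main} they all coincide, i.e., $u$ is radial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:GN}]
A non-trivial solution $v$ satisfies
\begin{equation}
\label{nehari}
\lambda\,\int_\Omega v^2\,dx-\int_\Omega|\nabla v|^2\,dx=\int_\Omega v^q\,dx>0,
\end{equation}
which requires $\lambda>\lambda_1(\Omega)$. Conversely, under this condition the quantity
\[
\Gamma=\sup_{\varphi\in W^{1,2}_0(\Omega)\setminus\{0\}}\frac{\lambda\,\|\varphi\|_{L^2(\Omega)}^2-\|\nabla\varphi\|^2_{L^2(\Omega)}}{\|\varphi\|^2_{L^q(\Omega)}},
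\]
is positive. It is finite and attained, by Rellich's Theorem and the interpolation inequality $2\,\lambda\,\|\varphi\|^2_{L^2}\le \|\nabla\varphi\|^2_{L^2}+C\,\|\varphi\|^2_{L^q}$.
\par
Let $\varphi$ be an extremal, normalized by $\Gamma\,\|\varphi\|_{L^q}^{2-q}=1$. Then $-\Delta\varphi=\lambda\,\varphi-\beta$, where $\beta$ belongs almost everywhere to the subdifferential of $|t|^q/q$ at $\varphi$. Thus $\varphi$ is bounded and belongs to $W^{2,r}_{\rm loc}(\Omega)$, and $\beta=0$ almost everywhere on $\{\varphi=0\}$. The same applies to the extremal $|\varphi|$, which is therefore a solution.
\par
By Theorem \ref{teo:main}, $|\varphi|$ is the sum of $k\ge 1$ disjoint translates of a bump $u$. By \eqref{nehari}, its quotient equals
\[
\left(k\,\int_\Omega u^q\,dx\right)^{1-\frac{2}{q}}.
\]
This is strictly decreasing in $k$, so maximality gives $k=1$. Hence $\{\varphi\not=0\}$ is connected and either $\varphi$ or $-\varphi$ is a bump. All the bumps have the same quotient, thus all of them are extremals.
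\end{proof}

\appendix

\section{An elementary inequality}

\begin{lm}
\label{lm:inequality}
Under assumption \eqref{H}, for every $s,t>0$ we have
\[
t\,\big(f'(s)-f'(t)\big)\le h(t)\,\log\frac{h(s)}{h(t)}.
\]
\end{lm}
\begin{proof}
Since $f''(r)=h'(r)/r$, we can write
\[
f'(s)-f'(t)-\frac{h(t)}{t}\,\log\frac{h(s)}{h(t)}=\int_t^s\left(\frac{h(r)}{r}-\frac{h(t)}{t}\right)\frac{h'(r)}{h(r)}\,dr.
\]
The integrand is non-positive for $r>t$ and non-negative for $r<t$. In both cases the integral is non-positive.
\end{proof}

\begin{oss}
For $f(t)=t^{q-1}$ with $q>2$, the same formula shows that the inequality is reversed. This is where the proof of Proposition \ref{prop:key} breaks down for the Lane-Emden equation.
\end{oss}

\section{A gradient estimate on convex sets}

On a smooth convex set, the next result would follow from the fact that the gradient points along the inner normal at the boundary. A blow-up argument removes the need for regularity.

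\begin{lm}
\label{lm:gradient}
Let $U\ge 0$ be a bounded Lipschitz function on $\R^{N+2}$, which vanishes outside $\Omega\times\R^2$ and has bounded Laplacian in $\Omega\times\R^2$. For every $\varepsilon>0$ there exists $t>0$ such that
\[
\langle\nabla_x U(x,y),x-z\rangle\le \varepsilon,\qquad \mbox{ for all } x,z\in\Omega \mbox{ and } y\in\R^2 \mbox{ with } U(x,y)\le t.
\]
\end{lm}
\begin{proof}
Otherwise there are $X_k=(x_k,y_k)$ and $z_k$ such that $U(X_k)\to 0$ and
\begin{equation}
\label{absurd}
\langle\nabla_x U(X_k),z_k-x_k\rangle<-\varepsilon.
\end{equation}
We can suppose that $z_k-x_k\to e\in\R^N$ and that $d_k=d(x_k)$ converges. If the limit of $d_k$ is positive, the interior $C^{1,\alpha}$ estimate and $U\ge 0$ imply that $\nabla U(X_k)\to 0$, against \eqref{absurd}. Thus $d_k\to 0$.
\par
We set
\[
V_k(X)=\frac{U(X_k+d_k\,X)}{d_k},\qquad \Omega_k=\frac{\Omega-x_k}{d_k}.
\]
The convex set $\Omega_k$ contains the unit ball and has a boundary point on the unit sphere. The functions $V_k$ are equi-Lipschitz, they vanish outside $\Omega_k\times\R^2$ and they satisfy $|\Delta V_k|\le C\,d_k$ inside. Up to a subsequence, they converge locally uniformly to a Lipschitz function $V\ge 0$, which vanishes on a half-space. Near the origin the convergence is $C^1$. By identifying $e$ with $(e,0)$, we get from \eqref{absurd}
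\begin{equation}
\label{absurd2}
\langle\nabla V(0),e\rangle\le -\varepsilon.
\end{equation}
Fix $s>0$ and suppose that $V(X)>0$. Then a fixed ball around $X$ lies in $\Omega_k\times\R^2$ for $k$ large. The point $(z_k-x_k)/d_k$ belongs to $\Omega_k$, so by convexity
\[
(1-s\,d_k)\,\Omega_k+s\,(z_k-x_k)\subset\Omega_k.
\]
Hence a fixed ball around $X+s\,e$ lies in $\Omega_k\times\R^2$ for $k$ large, too. This proves that both $V$ and $V(\cdot+s\,e)$ are harmonic on $\{V>0\}$.
\par
It follows that $W=(V-V(\cdot+s\,e))_+$ is subharmonic in $\R^{N+2}$. It is bounded, because $V$ is Lipschitz, and it vanishes on a half-space. The mean value inequality on large balls gives $W\le (\sup W)/2$, so that $W\equiv 0$. Thus $V(s\,e)\ge V(0)$ for every $s>0$, which contradicts \eqref{absurd2}.
\end{proof}

\end{document}
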